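# Graphs with second largest eigenvalue at most 1: a solution of Hoffman's problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize all graphs whose second largest adjacency eigenvalue is at most 1. Call a graph irreducible if no proper module contains an edge. We show that an irreducible graph satisfies the bound exactly when it is an intersection graph of $(-1)$-curves on a very general blow-up of the plane. Such a graph comes from a binary code with distances 2 and 4, or from the lattice $E_8$, or lies in one sporadic graph on 31 vertices. Every other connected example arises from an irreducible one by a single attachment, subject to one numerical inequality. We also prove that the class has finitely many minimal forbidden induced subgraphs, and that one of them has more than $10^{10^{12}}$ vertices.

## 1. Introduction

For a graph with adjacency matrix $A$, put $Q=A-I$. Let $\mathcal G$ be the class of graphs with $\lambda_2\le1$, that is, those for which $Q$ has at most one positive eigenvalue. Hoffman asked for a characterization of $\mathcal G$, and Cvetković [7] began its study in 1982. The class contains the complements of all graphs with least eigenvalue at least $-2$, which were classified by Cameron, Goethals, Seidel and Shult [2].

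Previous results are of three kinds.

* **Restricted families.** The members of $\mathcal G$ are known among, for example, bipartite graphs [16], diamond-free graphs [13], claw-free graphs [6] and planar graphs [11].
* **Smaller bounds.** Chen, Cha, Shan and Liu [4] characterized the graphs with $\lambda_2\le(\sqrt5-1)/2$. For that bound there are finitely many minimal forbidden induced subgraphs, by work of Cvetković and Simić (see [4, 8]).
* **Large cliques.** Building on [5], Chen, Cha and Shan [3] solved Hoffman's problem for graphs with clique number at least 90, by a computer-assisted proof. They record the general problem as open.

We solve the problem without restriction.

### The constructions

A *$\{2,4\}$-set* is a nonempty finite set $X\subset\mathbb R^n$ in which distinct points have squared distance 2 or 4. A *configuration* $C=(X,Z)$ consists of a $\{2,4\}$-set $X$ and a possibly empty set $Z$ of functions $z(x)=\pm x_i+\text{const}$. These functions must have distinct gradients and take only the values 0 and 1 on $X$. The graph $G(C)$ has vertex set $X\cup Z$, with

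$$x\sim x'\iff |x-x'|^2=4,\qquad x\sim z\iff z(x)=1,\qquad z\sim z'\iff z+z'\text{ is constant}.$$

Let $\rho(C)$ be the least squared radius of a sphere that passes through all of $X$ and whose centre $o$ satisfies $z(o)=0$ for all $z\in Z$. Put $\rho(C)=\infty$ if there is no such sphere, and write $\rho(X)=\rho(X,\varnothing)$.

A graph is *basic* if it is one of the following.

**(A)** A *cube graph*: $G(X,Z)$ with $X\subseteq\{0,1\}^n$ and $Z\subseteq\{x_i,\,1-x_i:1\le i\le n\}$. Thus $X$ is any binary code with Hamming distances in $\{2,4\}$.

**(B)** An *$E_8$-graph*: $G(X,\varnothing)$ with $X$ contained in the root lattice $E_8$. These graphs have at most 45 vertices, by Blokhuis's bound $\binom{d+2}2$ for two-distance sets in $\mathbb R^d$ [1].

**(C)** An induced subgraph of the 31-vertex graph $\Sigma$, which consists of:

* the 16 words $x\in\{0,1\}^5$ of even weight, two words being adjacent at Hamming distance 4;
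* a clique of ten vertices $(j,\varepsilon)$, with $1\le j\le5$ and $\varepsilon\in\{0,1\}$, where $(j,\varepsilon)\sim x$ if and only if $x_j=\varepsilon$;
* five vertices $t_j$, where $t_j$ is adjacent only to $(j,0)$ and $(j,1)$.

A *module* is a vertex set $W$ such that each vertex outside $W$ is adjacent to all of $W$ or to none of it. A graph is *irreducible* if it has an edge and no module other than the whole vertex set contains an edge. Irreducible graphs are connected.

For a graph $W$, put $\kappa(W)=\mathbf 1^{\mathsf T}y$, where $Q_Wy=\mathbf1$. When a solution $y$ exists, this value does not depend on its choice. We shall see that one exists for every irreducible basic graph except $K_2$, and we set $\kappa(K_2)=\infty$. Finally, $C[W]$ denotes the disjoint union of $G(C)$ and $W$, with all edges between $W$ and $X$ added.

### Results

A graph lies in $\mathcal G$ exactly when it has at most one component with more than two vertices and that component lies in $\mathcal G$. So it suffices to treat connected graphs.

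**Theorem 1.** *Let $G$ be a connected graph with at least two vertices.*

1. *If $G$ is irreducible, then $\lambda_2(G)\le1$ if and only if $G$ is basic.*
2. *Otherwise, $\lambda_2(G)\le1$ if and only if $G\cong C[W]$ for an irreducible basic graph $W$ and a configuration $C$ with*
$$\rho(C)\le1+\kappa(W).$$

The next statement completes the classification by describing all configurations in terms of $\mathbb Z^n$ and $E_8$. A *join* of $\{2,4\}$-sets is a union of isometric copies of them in which points of different copies have squared distance 4.

**Proposition 2.**

1. *Every $\{2,4\}$-set is isometric to a subset of some $\mathbb Z^n\oplus E_8^{\,j}$, or is a join of such sets.*
2. *The join of $\{2,4\}$-sets $X_1,\dots,X_r$, $r\ge2$, exists exactly when the numbers $\rho_i=\rho(X_i)$ are finite and one of the following holds, where $\eta=\sum_i(2-\rho_i)^{-1}$:*
   * *all $\rho_i\le2$;*
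   * *one $\rho_i$ exceeds $2$, all the others are less than $2$, and $\eta\le0$.*

   *The join has $\rho=2-1/\eta$. This is read as $2$ if some $\rho_i=2$, and as $\infty$ if $\eta=0$.*
3. *Up to isometry, every configuration has $X\subseteq\mathbb Z^m\times S$, with $Z$ depending only on the first $m$ coordinates. Here $S$ is either a $\{2,4\}$-set or a union of two $\{2,4\}$-sets $S_0,S_1$ with all squared distances between them equal to $3$. Such a union exists exactly when $\rho(S_0)+\rho(S_1)\le3$.*

As in [2], the finitely many exceptional graphs are described by a representation and are not listed individually. The main step in the proof is a geometric characterization.

**Theorem 3.** *An irreducible graph has $\lambda_2\le1$ if and only if $A-I$ is the intersection matrix of a set of $(-1)$-curves on the blow-up of $\mathbb P^2_{\mathbb C}$ at finitely many very general points.*

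We also settle the finiteness of the list of forbidden subgraphs, and show that the list cannot in practice be written down.

**Theorem 4.** *The class $\mathcal G$ has only finitely many minimal forbidden induced subgraphs. At least one of them has more than $10^{10^{12}}$ vertices.*

The Lorentzian lattice of a graph, used in Section 2, goes back to Neumaier and Seidel [15]. The pivots in Lemma 5 are Gallai's forcing relation [10]. No proof in this paper requires a computer calculation.

## 2. From graphs to exceptional curves

### 2.1 Exceptional classes

For $n\ge3$, let $I_{1,n}$ be the lattice with orthogonal basis $h,e_1,\dots,e_n$, where $h^2=1$ and $e_i^2=-1$. Put $k=3h-\sum e_i$. The Weyl group $\mathcal W_n$ is generated by the reflections $x\mapsto x+(x\cdot\alpha)\alpha$ with $\alpha=e_i-e_j$ or $\alpha=h-e_i-e_j-e_l$, for distinct indices. It fixes $k$.

The orbit $\mathcal E_n=\mathcal W_ne_n$ is the set of *exceptional classes*. They satisfy $v^2=-1$ and $k\cdot v=1$. They include $e_i$, $h-e_i-e_j$ and $2h-e_1-\dots-e_5$.

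By Nagata's theorem [14] (see also [9]), $\mathcal E_n$ is the set of classes of $(-1)$-curves on the blow-up of the plane at $n$ very general points. We use two standard consequences.

* **(N1)** Distinct exceptional classes have nonnegative product.
* **(N2)** $\mathcal E_n\cap e_n^\perp=\mathcal E_{n-1}$ for $n\ge4$.

A *realization* of a graph is a set of exceptional classes with Gram matrix $Q$. A graph with a realization lies in $\mathcal G$, because $I_{1,n}$ has signature $(1,n)$. The graph $K_2$ clearly has a realization. To prove Theorem 3, we fix an irreducible $G\in\mathcal G$ with vertex set $V$, $|V|\ge3$, and construct a realization of it.

### 2.2 All edges are equivalent

Let $L$ be $\mathbb Z^V$ with the form $Q$, modulo its radical. Since $\lambda_1(G)>1$, this is an integral lattice with exactly one positive direction. We regard $V$ as a generating subset of $L$.

A *$(-1)$-vector* is a vector of square $-1$. If $a,b\in L$ are orthogonal $(-1)$-vectors, then
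$$\sigma_{ab}(x)=x+\bigl(x\cdot(a-b)\bigr)(a-b)$$
is an automorphism of $L$. It exchanges $a$ and $b$, and fixes every $x$ with $x\cdot a=x\cdot b$.

A *fibre* is an image under $\operatorname{Aut}L$ of a vector $a+b$, where $ab$ is an edge. Fibres have square zero. No edge is a module, so every fibre has product 1 with some vector of $L$. Hence:

**(P)** A fibre is nonzero and is primitive in every integral lattice containing $L$.

**Lemma 5.** *For every triangle $abc$ of $G$ there is a $(-1)$-vector $w\in L$ with $w\cdot c=0$ and $\{w\cdot a,\,w\cdot b\}=\{0,1\}$.*

*Proof.* A *pivot* replaces an edge $xy$ by an edge $x'y$, where $x,x'$ are distinct and nonadjacent. Let $U$ be the set of ends of edges reachable from $ab$ by pivots. A vertex outside $U$ is adjacent to both or neither of the ends of each reachable edge. Thus $U$ is a module, and so $U=V$.

Consequently some sequence of pivots starting at $ab$ leaves the neighbourhood of $c$. Let $a'b'\to w'b'$ be the first pivot that does so. Then $w'\not\sim a'$, so $w'\ne c$, and $w'\not\sim c$.

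Each earlier pivot $xy\to x'y$ is induced by $\sigma_{xx'}$, which fixes $y$ and $c$. So some automorphism $\phi$ fixes $c$ and maps $\{a,b\}$ to $\{a',b'\}$. Take $w=\phi^{-1}(w')$. ∎

**Lemma 6.** *The fibres form a single orbit of $\operatorname{Aut}L$.*

*Proof.* Since $G$ is connected, it suffices to compare incident edges $ab$ and $ac$. If $b\not\sim c$, use $\sigma_{bc}$.

In a triangle $abc$, take $w$ as in Lemma 5, say with $w\cdot a=1$. Then $\sigma_{cw}\sigma_{bw}$ maps $a+b$ to $a+c$. Thus each edge of a triangle is equivalent to another edge of that triangle, and hence all three are equivalent. ∎

### 2.3 Coordinates relative to an edge

Fix an edge $uv$ and put $f=u+v$. Partition $V=Z\cup X\cup Y$ according as the product with $f$ is 0, 1 or 2. A *section* is a $(-1)$-vector of $L$ whose product with $f$ is 1. Choose $s\in X$, which is possible because $\{u,v\}$ is not a module.

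The lattice $\langle f,s\rangle$ is unimodular, so $L=\langle f,s\rangle\oplus N$ with $N$ negative definite. On $N$ we use the positive norm $|g|^2=-g^2$. Splitting off the vectors of norm 1 gives
$$N=\mathbb Z^m\oplus N',$$
where every nonzero vector of $N'$ has norm at least 2. Let $\pi=(\gamma,\nu):L\to\mathbb Z^m\oplus N'$ be the orthogonal projection.

For $g\in f^\perp$ we have $g=\pi(g)+(g\cdot s)f$ and $|\pi(g)|^2=-g^2$. Thus $m$ is the largest number of pairwise orthogonal $(-1)$-vectors in $f^\perp$. By Lemma 6, the same holds with any fibre in place of $f$. Also $\nu(Z)=\{0\}$, and

$$|\pi(x-x')|^2=2+2\,x\cdot x',\qquad |\pi(y-2x)|^2=5+4\,x\cdot y. \tag{1}$$

The first identity holds for $(-1)$-vectors with $x\cdot f=x'\cdot f$. The second holds for a section $x$ and $y\in Y$.

**Lemma 7.** *Let $x,x'$ be sections whose sum is a fibre. Then $\gamma(x-x')$ is nonzero and has entries in $\{0,\pm1\}$. In particular, $|\nu(x-x')|^2\le3$.*

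*Proof.* We have $x\cdot x'=1$, so $|\pi(x-x')|^2=4$.

Suppose $\gamma(x-x')=0$. Add a multiple of $f$ to each standard basis vector of $\mathbb Z^m$ to make it orthogonal to $x$. The resulting vectors are also orthogonal to $x'$. Together with $x$, they form $m+1$ pairwise orthogonal $(-1)$-vectors in $(x+x')^\perp$, which is impossible.

If some entry is $\pm2$, then $x-x'=2e+jf$ with $e\in L$ and $j\in\mathbb Z$. Multiplying by $x$ gives $-2=2e\cdot x+j$, so $j$ is even. Then $x+x'\in2L$, contrary to (P). ∎

Let $y\in Y$. Lemma 5, applied to the triangle $uvy$, gives a section $w$ orthogonal to $y$ and to one vertex $u_y\in\{u,v\}$. The vector $w'=y+u_y-w$ is also a section orthogonal to $y$ and $u_y$. We fix such a pair $w,w'$ and call them the *halves* of $y$. Their sum is a fibre, so
$$\nu(y)=\nu(w)+\nu(w'),\qquad d_y:=|\nu(w-w')|^2\in\{0,2,3\}.$$
By Lemma 7, $\gamma(w-w')$ has $4-d_y$ odd entries. None of them is in the coordinate of $\gamma(u_y)$. Therefore

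$$\gamma(y)\text{ has exactly }5-d_y\text{ odd entries}. \tag{2}$$

Let $S\subset N'$ consist of the images under $\nu$ of the vertices of $X$ and of all the halves. Then $0=\nu(s)\in S$, and $S$ generates $N'$.

**Lemma 8.** *Distinct points of $S$ have squared distance $2$ or $3$.*

*Proof.* Only the upper bound needs proof. For two vertices of $X$, or for the two halves of one vertex, it follows from (1) and Lemma 7.

*A vertex $x\in X$ and the halves of $y\in Y$.* Let $D_1,D_2$ be the squared distances from $\nu(x)$ to the images of the halves. By (1), (2) and the parallelogram law,
$$(5-d_y)+(2D_1+2D_2-d_y)\le9.$$
So $D_1+D_2\le5$. If one $D_i$ vanishes, the other equals $d_y\le3$. Otherwise both are at least 2, and hence at most 3.

*The halves $w_1,w_2$ of $y$ and the halves $w_3,w_4$ of $y'\ne y$.* Put $d=d_y$, $d'=d_{y'}$ and $D_{ij}=|\nu(w_i-w_j)|^2$. By (2), $|\gamma(y-y')|^2\ge|d-d'|$. Hence
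$$D_{13}+D_{14}+D_{23}+D_{24}=|\nu(y-y')|^2+d+d'\le4+2\min(d,d').$$
Suppose first that none of the four terms vanishes. If $\min(d,d')\le2$, they all equal 2. If $d=d'=3$, exactly two of them are odd, because norms are additive modulo 2. Their sum is at most 10, so they are $2,2,3,3$ in some order.

Now suppose that one term vanishes, say $D_{13}=0$. Then $D_{23}=d$, $D_{14}=d'$ and $D_{24}=|\nu(y-y')|^2\le4$. Assume $D_{24}=4$. Then $y\cdot y'=1$ and $\gamma(y)=\gamma(y')$, and so $d=d'$ by (2). It follows that
$$|\pi(y'-2w_1)|^2=|\gamma(y-2w_1)|^2+d=|\pi(y-2w_1)|^2.$$
By (1), $y'\cdot w_1=y\cdot w_1=0$. So $\sigma_{u_yw_1}$ maps $y$ and $y'$ to the sections $y+u_y-w_1$ and $y'+u_y-w_1$. Their sum is a fibre, since $yy'$ is an edge. Their difference $y-y'$ has $\gamma=0$, contradicting Lemma 7. ∎

### 2.4 Proof of Theorem 3

Split $S$ according to the parity of the norm. By Lemma 8, squared distances are 2 within each part and 3 between the parts. Such a set embeds isometrically in a unit cube: send one part to distinct basis vectors $\epsilon_i$ and the other to vectors $\epsilon_0+\epsilon'_j$, using new basis vectors. After a symmetry of the cube, $0\in S$ maps to 0. The embedding then preserves inner products, so it extends to a lattice embedding $N'\to\mathbb Z^{m'}$.

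Adding unused coordinates if necessary, we obtain
$$L\subseteq L'=\langle f,s\rangle\oplus\langle e_1,\dots,e_M\rangle,\qquad M\ge8,$$
where the $e_i$ are pairwise orthogonal $(-1)$-vectors. With $h=f+s$ and $e_{M+1}=s$, this identifies $L'$ with $I_{1,M+1}$.

In these coordinates, $\pi(x-x')$ has entries in $\{0,\pm1\}$ for $x,x'\in X$. For $y\in Y$, the vector $\pi(y)$ has exactly five odd entries, namely $5-d_y$ old ones and $d_y$ new ones. Since $|\pi(y-2x)|^2\le9$, we obtain

$$|(x-x')\cdot e_i|\le1,\qquad |(y-2x)\cdot e_i|\le2\qquad(x,x'\in X,\ y\in Y,\ i\le M). \tag{3}$$

We claim that the signs of $e_1,\dots,e_M$ can be chosen so that

$$Z\subseteq\{e_i,\ f-e_i:i\le M\},\qquad 0\le x\cdot e_i\le x\cdot f\quad(x\in X\cup Y,\ i\le M). \tag{4}$$

Fix $i$. There are three cases.

* *Some $z\in Z$ has $\pi(z)=\pm e_i$.* Since $z\cdot s\in\{0,1\}$, we can choose the sign so that $z=e_i$ or $z=f-e_i$. The inequalities follow from $x\cdot z\in\{0,1\}$. Any other $z'\in Z$ with $\pi(z')=\pm e_i$ is adjacent to $z$, and $z+z'$ is a nonnegative multiple of $f$. By (P), $z'=f-z$.
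* *There is no such $z$, and $X\cdot e_i\ne\{0\}$.* Since $s\cdot e_i=0$, (3) lets us choose the sign so that $X\cdot e_i=\{0,1\}$. Then (3) gives $0\le y\cdot e_i\le2$ for $y\in Y$.
* *There is no such $z$, and $X\cdot e_i=\{0\}$.* By (3), it suffices to exclude $y\cdot e_i>0>y'\cdot e_i$ for $y,y'\in Y$. In that event (1) forces $y\cdot e_i=1$, $y\cdot y'=1$ and $y'-y=2e_i+jf$ for some $j$. Multiplying by $y$ gives $j=0$. So $y+y'\in2L'$, contrary to (P).

This proves (4), and shows that the vertices of $Z$ are exceptional classes.

A $(-1)$-vector $x$ with $t=x\cdot f>0$ is determined by $t$ and the numbers $m_i=x\cdot e_i$, $i\le M$. The Weyl group contains the permutations of these coordinates. It also contains the reflection in $f-e_i-e_j$, which fixes $f$ and replaces $(m_i,m_j)$ by $(t-m_j,\,t-m_i)$.

For $x\in X$, the $m_i$ lie in $\{0,1\}$ and have even sum by (1). So these operations carry $x$ to $s=e_{M+1}$. For $y\in Y$, five of the $m_i$ equal 1 and the rest equal 0 or 2. The move $(1,2)\mapsto(0,1)$ removes each 2, so $y$ is carried to $2h-e_1-\dots-e_5$. Hence $V\subseteq\mathcal E_{M+1}$. ∎

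The proof embeds $L$ in $I_{1,n}$ with $k\cdot v=1$ for every vertex $v$. If $Qc=0$, then $\sum c_vv=0$ in $L$, and so $\sum c_v=0$. Thus $\mathbf1$ lies in the range of $Q$, and $\kappa(G)$ is defined.

## 3. The irreducible graphs

A *standard basis* is an image of $(h,e_1,\dots,e_n)$ under $\mathcal W_n$. Call $D\in I_{1,n}$ *nef* if $D\cdot v\ge0$ for all $v\in\mathcal E_n$. The *type* of $D$ is $(D^2,\,k\cdot D)$.

Since $h=(h-e_1-e_2)+e_1+e_2$, a nef class has $D\cdot h\ge0$. The reverse Cauchy–Schwarz inequality therefore gives:

**(R)** If $D,D'$ are nef and $D^2=D'^2>0$, then $D\cdot D'\ge D^2$, with equality only if $D=D'$.

By (N1), a sum of exceptional classes is nef as soon as its product with each summand is nonnegative.

**Lemma 9.** *In a suitable standard basis, a nef class of type $(0,2)$, $(1,3)$, $(3,3)$ or $(4,4)$ equals, respectively,*
$$h-e_1,\qquad h,\qquad 3h-e_1-\dots-e_6,\qquad 3h-e_1-\dots-e_5.$$

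*Proof.* This is the usual Cremona reduction. Choose a standard basis in which $D=dh-\sum m_ie_i$ has $d$ minimal and $m_1\ge\dots\ge m_n\ge0$. Minimality gives $d\ge m_1+m_2+m_3$. Hence
$$D^2-m_3\,k\cdot D=d(d-3m_3)-\sum_i m_i(m_i-m_3)\ge(d-m_1)(d-3m_3)\ge0.$$
If $m_3\ge1$, the listed types force $m_3=1$ and $d=3$. All $m_i$ are then 0 or 1, giving one of the last two classes.

If $m_3=0$, then $4\ge k\cdot D\ge2d$. The value $d=2$ would give $k\cdot D=4>D^2$, which is not a listed type. So $d=1$, giving one of the first two classes. ∎

Let $V\subset\mathcal E_n$ realize a connected graph $G$ with at least three vertices.

**Lemma 10.** *If a nef class $f$ of type $(0,2)$ satisfies $f\cdot v\le1$ for all $v\in V$, then $G$ is a cube graph.*

*Proof.* Take $f=h-e_1$. For $i\ge2$, both $e_i$ and $f-e_i$ are exceptional. A vertex orthogonal to $f$ is one of these classes. Otherwise (N1) would make it orthogonal to all of them, and hence a multiple of $f$.

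A vertex $v$ with $v\cdot f=1$ defines a binary word $(v\cdot e_i)_{i\ge2}$. The words of two such vertices have Hamming distance $-(v-v')^2=2+2\,v\cdot v'$. The classes $e_i$ and $f-e_i$ act on the words as the functions $x_i$ and $1-x_i$. ∎

**Proof of Theorem 1(1).** We show that $G$ is basic. Choose the realization with $n\ge9$ minimal.

If $n=9$, then $k^2=0$ and $k^\perp/\mathbb Zk$ is the negative definite $E_8$ lattice. The images of the vectors $v-e_9$ have squared distances $2+2\,v\cdot v'$. So $G$ is an $E_8$-graph.

Assume now that $n\ge10$ and that $G$ is not a cube graph. We have two facts.

* **(a)** Every exceptional class has positive product with some vertex. For a vertex this follows from connectivity. For any other class it follows from (N1), (N2) and the minimality of $n$.
* **(b)** If $v\in V$, $e\in\mathcal E_n$ and $v\cdot e=1$, then some $w\in V$ has $(v+e)\cdot w\ge2$. This follows from Lemma 10.

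*Step 1: if a nef class $\Phi$ of type $(4,4)$ has $\Phi\cdot v\le2$ for all $v\in V$, then $G$ is an induced subgraph of $\Sigma$.*

Take $\Phi=3h-e_1-\dots-e_5=k+\sum_{i>5}e_i$. Then $\sum_{i>5}v\cdot e_i\le1$ for $v\in V$. So each vertex is one of the following:

* a class $e_i$ with $i>5$;
* one of the 16 members of $\mathcal E_5$;
* a class $g-e_i$ with $i>5$, where $g\in I_{1,5}$, $g^2=0$ and $\Phi\cdot g=2$.

In the last case, Cauchy–Schwarz gives $(3d-2)^2\le5d^2$ for $d=g\cdot h$, so $d\in\{1,2\}$. The solutions are $g_j=h-e_j$ and $g_j'=\Phi-g_j$ for $1\le j\le5$. Two distinct solutions have product 2 if they form a pair $\{g_j,g_j'\}$, and product 1 otherwise.

By (a), each $i>5$ occurs in some vertex $g-e_i$. By (b), whenever $g-e_i$ is a vertex, so is $\Phi-g-e_i$. Distinct indices $i,l$ cannot use the same pair, because $(g_j-e_i)\cdot(g_j'-e_l)=2$. There are only five pairs, so $n=10$, and after relabelling
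$$V\subseteq\mathcal E_5\cup\{g_j-e_{5+j},\ g_j'-e_{5+j},\ e_{5+j}:1\le j\le5\}. \tag{5}$$
The right side realizes $\Sigma$. A class $\ell\in\mathcal E_5$ corresponds to the word $(\ell\cdot g_j')_j$, and the other classes correspond to $(j,0)$, $(j,1)$ and $t_j$.

*Step 2: coordinates relative to a triangle.*

By (b), $G$ has a triangle. The sum $T$ of its vertices is nef of type $(3,3)$. So we may take $T=k+\sum_{i\in I}e_i$, where $I=\{7,\dots,n\}$. For a vertex $v\notin\{e_i:i\in I\}$, the numbers $v\cdot e_i$, $i\in I$, are nonnegative and have sum $T\cdot v-1\le2$.

Call $i\in I$ *simple* if $v\cdot e_i\le1$ for all $v\in V$. Call distinct $i,j\in I$ *linked* if some vertex has $v\cdot e_i=v\cdot e_j=1$.

Suppose that two simple indices $i,j$ are not linked. By (a) and (b), there are adjacent vertices $v,w$ with $v\cdot e_i=w\cdot e_i=1$. Then $\Phi=v+w+2e_i$ is nef of type $(4,4)$. Define $\Phi'=v'+w'+2e_j$ in the same way. Since $i,j$ are not linked,
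$$\Phi\cdot\Phi'=(v+w)\cdot(v'+w')\le4.$$
By (R), $\Phi=\Phi'$. Every vertex $x$ has $x\cdot e_i\le0$ or $x\cdot e_j\le0$, so $\Phi\cdot x\le2$. Step 1 then finishes the proof.

*Step 3: the simple indices cannot be pairwise linked.*

Suppose they are. If $i$ is not simple, some vertex has the form $v_0-2e_i$ with $v_0\in I_{1,6}$ and $v_0^2=T\cdot v_0=3$. Since $T^\perp$ is negative definite, $v_0=T$. Every vertex $w$ with $T\cdot w\ge2$ must then have $w\cdot e_i\ge1$. It follows that all other indices are simple and that no two of them are linked. This is impossible, as $|I|\ge4$. So all indices are simple and pairwise linked.

Put $J=\{7,8,9,10\}$. For a pair $P\subset J$, let $e_P=\sum_{i\in P}e_i$. Let $V_P$ be the nonempty set of vertices having product 1 with both summands of $e_P$.

For $v\in V_P$, the class $v+e_P\in I_{1,6}$ is nef of type $(1,3)$. If $v'\in V_{J\setminus P}$, then
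$$(v+e_P)\cdot(v'+e_{J\setminus P})=v\cdot v'\le1,$$
so the two classes are equal by (R). Thus the three partitions of $J$ into two pairs determine classes $H_1,H_2,H_3$, with $V_P=\{H_t-e_P\}$ for each pair $P$ of the $t$-th partition. Pairs from different partitions share one element, so $H_t\cdot H_{t'}\le2$.

Consider a vertex $x$ other than the four vertices $H_t-e_P$ with $t=2,3$. It has $x\cdot e_P\le0$ for some pair $P$ of the first partition. Hence $H_1\cdot x\le1$.

Choose a standard basis $h',e_1',\dots,e_n'$ with $h'=H_1$, and call $v\cdot h'$ the degree of $v$. The equations $v^2=-1$ and $k\cdot v=1$ show that an exceptional class of degree 0 is some $e_a'$. They also show that one of degree 2 is $2h'$ minus five distinct $e_a'$. In particular, the classes $e_i$, $i\in J$, are among the $e_a'$.

If $H_t\ne H_1$, then $H_t-e_P$ has degree 2, and therefore
$$H_t=2h'-\sum_{a\in A_t}e_a',\qquad |A_t|=3.$$
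If both $H_2$ and $H_3$ differ from $H_1$, then $H_2\cdot H_3\le2$ gives $|A_2\cap A_3|\ge2$. So we can choose an index $a$ lying in every $A_t$ that is defined. Every vertex has degree at most 2, and those of degree 2 have product 1 with $e_a'$. Thus $h'-e_a'$ has product at most 1 with every vertex. By Lemma 10, $G$ is a cube graph, a contradiction.

Together with Theorem 3, this shows that every irreducible member of $\mathcal G$ is basic; the case of $K_2$ is trivial. Conversely, $\Sigma\in\mathcal G$ by (5). Cube graphs and $E_8$-graphs lie in $\mathcal G$ because their forms $Q$ are negative semidefinite on a hyperplane, by Lemma 11 below. ∎

**Corollary.** *A connected triangle-free graph has $\lambda_2\le1$ if and only if it is a cube graph.*

*Proof.* We may assume there are at least three vertices. A proper module containing an edge would give a triangle, so the graph is irreducible. Apply Theorem 3, and then Lemma 10 with $f$ the sum of the ends of an edge. ∎

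## 4. The reducible graphs

Let $F$ be a graph with a vertex partition $X\cup Z$, where $X\ne\varnothing$. For $c\in\mathbb R^{X\cup Z}$, put $\tau(c)=\sum_{x\in X}c_x$.

**Lemma 11.** *The graph $F$, with this partition, is the graph of a configuration $C=(X,Z)$ if and only if $Q_F$ is negative semidefinite on $\ker\tau$. In that case*
$$\sup_{\tau(c)=1}c^{\mathsf T}Q_Fc=\rho(C)-1.$$

*Proof.* For a configuration, write $z(x)=z(0)+\langle g_z,x\rangle$. The entries of $Q_F$, including the diagonal ones, are
$$Q_{xx'}=\tfrac12|x-x'|^2-1,\qquad Q_{xz}=z(x),\qquad Q_{zz'}=-\langle g_z,g_{z'}\rangle.$$
So, for any choice of origin,
$$c^{\mathsf T}Q_Fc=\tau(c)\Bigl(\sum_xc_x(|x|^2-1)+2\sum_zc_zz(0)\Bigr)-\Bigl|\sum_xc_xx-\sum_zc_zg_z\Bigr|^2. \tag{6}$$
This is nonpositive on $\ker\tau$.

Conversely, suppose $-Q_F$ is positive semidefinite on $\ker\tau$, and factor out its radical to get a Euclidean space. Let $\delta_v$ denote the coordinate vectors, and fix $x_0\in X$. Represent $x\in X$ by $\delta_x-\delta_{x_0}$. Represent $z\in Z$ by the affine function with gradient $-\delta_z$ and value $A_{zx_0}$ at the origin. The gradients are unit vectors, pairwise orthogonal or opposite. So in suitable coordinates this is a configuration with graph $F$.

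Now take a sphere as in the definition of $\rho(C)$, of squared radius $r$, and use its centre as the origin. Then (6) shows that the supremum is at most $r-1$.

On the other hand, suppose the supremum $\theta$ is finite. It is then attained at some $c$, and $Q_Fc=\theta\mathbf1_X$. Take the point $\sum c_xx-\sum c_zg_z$ as the origin. The equations indexed by $Z$ say that $z(0)=0$. Those indexed by $X$ say that $|x|^2$ is constant on $X$. By (6), this constant is $\theta+1$. ∎

Let $G$ be obtained from $F$ and a graph $W$ by joining $W$ completely to $X$. Suppose that $Q_W$ has exactly one positive eigenvalue and has $\mathbf1$ in its range. Then $Q_G$ is congruent to
$$Q_W\oplus\bigl(Q_F-\kappa(W)\mathbf1_X\mathbf1_X^{\mathsf T}\bigr).$$
By Lemma 11,

$$G\in\mathcal G\iff Q_F\preceq\kappa(W)\mathbf1_X\mathbf1_X^{\mathsf T}\iff F=G(C)\text{ for some }C=(X,Z)\text{ with }\rho(C)\le1+\kappa(W). \tag{7}$$

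If instead $W=K_2$ with ends $u,v$, use the vectors $\delta_u\pm\delta_v$. The difference splits off with negative square. The sum is isotropic and has product $2\tau(c)$ with each $c\in\mathbb R^{X\cup Z}$. So $Q_G$ is the orthogonal sum of a negative line, a hyperbolic plane and $Q_F|_{\ker\tau}$. Thus $G\in\mathcal G$ exactly when $F$ is the graph of a configuration $(X,Z)$. This agrees with the convention $\kappa(K_2)=\infty$.

**Proof of Theorem 1(2).** Sufficiency has just been shown.

For necessity, let $W$ be a minimal module of $G$ containing an edge. It is proper, because $G$ is not irreducible. Modules of $G[W]$ are modules of $G$, so $G[W]$ is irreducible. It lies in $\mathcal G$ by interlacing, and so it is basic.

Let $X$ be the set of vertices outside $W$ adjacent to $W$, and let $Z$ be the set of remaining vertices. Connectivity gives $X\ne\varnothing$. Now apply (7) or its version for $K_2$. ∎

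We next use Witt's classical theorem: a positive definite integral lattice generated by vectors of norm 1 and 2 is an orthogonal sum of lattices $\mathbb Z,A_n,D_n,E_6,E_7,E_8$. In particular, it embeds in some $\mathbb Z^n\oplus E_8^{\,j}$.

**Proof of Proposition 2.** (1) A $\{2,4\}$-set is the join of the components of its distance-$\sqrt2$ graph. Differences of points have integer inner products. The differences within one component generate a lattice that is generated by vectors of norm 2. Apply Witt's theorem.

(2) Consider the graph obtained from the graphs $G(X_i,\varnothing)$ by adding all edges between them. Let $t_i$ be the sum of $c$ over $X_i$. By Lemma 11, the supremum of $c^{\mathsf T}Qc$ for given $t_1,\dots,t_r$ is
$$\Bigl(\sum t_i\Bigr)^2-\sum(2-\rho_i)t_i^2,$$
where terms with $t_i=0$ are omitted. So the join exists exactly when $\sum(2-\rho_i)t_i^2\ge0$ on the hyperplane $\sum t_i=0$. In that case $2-\rho$ is the infimum of the same sum on $\sum t_i=1$.

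For positive $a_i$, the minimum of $\sum a_it_i^2$ subject to $\sum t_i=t$ is $t^2/\sum a_i^{-1}$. Applying this to the positive coefficients gives the stated conditions and formula.

(3) Translate so that $0\in X$. The points of $X$ and the gradients $g_z$ generate an integral lattice. Write it as $\mathbb Z^m\oplus N'$, where $N'$ has no vector of norm 1. Every $g_z$ lies in $\mathbb Z^m$.

The projection $S$ of $X$ to $N'$ has squared distances in $\{2,3,4\}$. Splitting it by the parity of the norm gives $S_0$ and $S_1$, the second possibly empty.

Two sets at constant mutual distance have orthogonal affine spans. Each lies on a sphere in its span, and the segment between the centres $o_0,o_1$ is orthogonal to both spans. So $3=\rho(S_0)+\rho(S_1)+|o_0-o_1|^2$. Such a placement exists exactly when $\rho(S_0)+\rho(S_1)\le3$. ∎

## 5. Forbidden subgraphs

We prove Theorem 4. Sections 5.1 and 5.2 give finiteness, and Section 5.3 gives the large example.

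### 5.1 Minimal forbidden subgraphs have bounded clique number

This step adapts the clique reduction of [3]. We use a theorem from [12], also stated as Lemma 2.5 of [3]: *a symmetric integer matrix with diagonal entries in $\{1,2\}$ is positive semidefinite if all its principal submatrices of order at most $10$ are.*

Let $F$ be a minimal forbidden graph with a clique $K$ of large size $\omega$. The graph formed by $K_{12}$ and one vertex adjacent to six of its vertices is not in $\mathcal G$, because the Schur complement of $Q_{K_{12}}$ is $1/5>0$. So every vertex $v$ of $F$ has at most five neighbours in $K$ or at most five non-neighbours in $K$. Put $b_v=0$ in the first case and $b_v=1$ in the second.

Let $U$ be a set of at most ten vertices. There is a clique $K'\subseteq K\setminus U$ of size $q=\omega-61$ with $U\cup K'\ne V(F)$, such that each $u\in U$ is adjacent to all of $K'$ if $b_u=1$ and to none of it if $b_u=0$. By minimality, $F[U\cup K']\in\mathcal G$. Taking a Schur complement gives
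$$Q_U\preceq\frac q{q-2}\,b_Ub_U^{\mathsf T}.$$
There are only finitely many possible pairs $(Q_U,b_U)$. So once $\omega$ exceeds an absolute constant, $Q_U\preceq b_Ub_U^{\mathsf T}$ for every such $U$. The quoted theorem then gives $Q_F\preceq bb^{\mathsf T}$. Hence $F\in\mathcal G$, a contradiction.

### 5.2 Bounded clique number

Say that a graph has *width at most $t$* if its vertices can be coloured with $t$ colours and partitioned into blocks of size at most $t$, so that adjacency between vertices in different blocks depends only on their colours.

Such a graph is determined by the adjacency rule and the number of blocks of each coloured isomorphism type. By Dickson's lemma, in any infinite family of graphs of width at most $t$, one is an induced subgraph of another. Adding a vertex raises the width to at most $2t+1$. Deleting a vertex from a minimal forbidden graph gives a member of $\mathcal G$. So finiteness follows from Section 5.1 and the next lemma.

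**Lemma 12.** *The members of $\mathcal G$ with clique number at most $\omega$ have width bounded in terms of $\omega$.*

*Proof.* Components $K_1$ and $K_2$ can be given their own blocks and one new colour. By Theorem 1, it therefore suffices to treat a graph $G(X,Z)$, using colours that distinguish $X$ from $Z$.

Let $X_1,\dots,X_r$ be the components of the distance-$\sqrt2$ graph on $X$. Then $r\le\omega$. Choose $p_i\in X_i$, and put $\hat x=x-p_i$ for $x\in X_i$. The vectors $\hat x$ and $g_z$ generate a lattice to which Witt's theorem applies. Embed it in an orthogonal sum of copies of $\mathbb Z$ and $E_8$. The *support* of a vector is the set of summands in which it has a nonzero component. Each $\hat x$ has support of size at most four.

Choose a maximal sequence of points, each of whose supports contains at least two summands absent from all earlier supports. Suppose $\omega+2$ of these supports form a sunflower, meaning that their pairwise intersections all equal one kernel. All but the earliest have at least two summands outside the kernel. The corresponding $\omega+1$ points are then pairwise adjacent, which is impossible. By the Erdős–Rado sunflower lemma, the sequence has bounded length.

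Let $I$ be the union of the supports in the sequence. It has bounded size. By maximality, every $\hat x$ meets at most one summand outside $I$, and so does every $g_z$.

For each summand outside $I$, form a block from the vertices whose vectors meet it. Make all other vertices singleton blocks. Colour $x$ by its component $X_i$, the part of $\hat x$ in $I$, and $|\hat x|^2$. Colour $z$ by the part of $g_z$ in $I$ and the values $z(p_1),\dots,z(p_r)$. The block sizes and the number of colours are bounded, and the colours determine adjacency between blocks. ∎

### 5.3 A very large minimal forbidden subgraph

For integers $a_i\ge2$, let $R(a)$ be the complete multipartite graph with parts of sizes $a_i-1$, and put $\eta(a)=\sum_i(1-1/a_i)$. This is the graph of a join of regular simplices, which has $\rho=2-1/\eta(a)$ by Proposition 2. Solving $Qy=\mathbf1$ gives $\kappa(R(a))=\eta(a)/(\eta(a)-1)$ when $\eta(a)\ne1$.

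Let $W$ be the disjoint union of $K_{1,2,6}$ and $K_1$, a graph that also occurs in the extremal example of [3]. Then $Q_W$ has one positive eigenvalue, and $\kappa(W)=85/43-1=42/43$. By (7), the graph $W\vee R(a)$, obtained by adding all edges between $W$ and $R(a)$, satisfies

$$W\vee R(a)\in\mathcal G\iff\sum_i\Bigl(1-\frac1{a_i}\Bigr)\le43. \tag{8}$$

Let $s_1,s_2,\ldots=2,3,7,43,\ldots$ be Sylvester's sequence, defined by $s_{i+1}-1=s_i(s_i-1)$. Take $a=(s_1,\dots,s_{44})$. Telescoping gives
$$\eta(a)=43+\frac1{s_{45}-1},$$
so $W\vee R(a)\notin\mathcal G$.

Deleting a vertex from the $i$-th part of $R(a)$ lowers $\eta$ by $1/(s_{i+1}-1)\ge1/(s_{45}-1)$. By (8), the resulting graph lies in $\mathcal G$. Hence every minimal forbidden induced subgraph of $W\vee R(a)$ contains all of $R(a)$. Its order is at least
$$s_{44}-1\ge(s_4-1)^{2^{40}}=42^{2^{40}}>10^{10^{12}}.$$
This completes the proof of Theorem 4. ∎
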